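\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\Acal}{\mathcal{A}}\newcommand{\Ecal}{\mathcal{E}}\newcommand{\ufr}{\mathfrak{u}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{A Hodge-type theorem for the modular symbols of $\SL_n$}
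\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Fourier coefficients of the geometric theta lift for $\SL_n$ are modular symbols of codimension $n-1$. For $n\geq 9$ and any subgroup of finite index in $\SL_n(\Z)$, we prove that these symbols and the Borel classes generate the cohomology in all degrees less than $2n-5$. This is about twice the stable range, and it is optimal. We also find the optimal range for $5\leq n\leq 8$. In particular, the theta lifts detect all unstable homology of degree $n-1$. In higher codimension, we show that the lowest Eisenstein classes attached to a cusp form on $\GL_{2g}$ are combinations of modular symbols exactly when a twisted exterior square $L$-function has a pole.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V=\Q^n$, and let $X=X_n$ be the space of inner products on $V_\R$ up to scaling. A \emph{splitting of genus $g$} is a decomposition $s=(A,B)$ of $V$ into rational subspaces with $\dim A=g$. It defines a totally geodesic submanifold
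\[
D_s\coloneqq\{z\in X \mid A\perp_z B\}
\]
of codimension $g(n-g)$. For a subgroup $\Gamma\subseteq\SL_n(\Z)$ of finite index, the image of $D_s$ in $\Gamma\backslash X$ has a Poincar\'e dual
\[
[D_s]\in H^{g(n-g)}(\Gamma;\C),
\]
which we call a \emph{modular symbol of genus $g$}. A second source of classes is given by the invariant forms $\beta_{4j+1}=\mathrm{tr}\big((z^{-1}dz)^{4j+1}\big)$ with $j\geq 1$. We write $\Lambda^\bullet$ for the exterior algebra on these \emph{Borel classes}. For $n\geq 4$ and $k<n-1$, it is known that $H^k(\Gamma;\C)=\Lambda^k$; see \cite{Bo,LS,BS}.

\subsection{A theta lift}
When $n=2$, the $D_s$ are the geodesics between cusps. In \cite{Br2}, Branchereau studies a theta lift from $H_1(\Gamma;\C)$ to modular forms of weight $2$ whose Fourier coefficients are intersection numbers with these geodesics, and relates it to the work of Borisov and Gunnells \cite{BG}. It is the first member of a family of lifts from $H_{n-1}(\Gamma;\C)$ to modular forms of weight $n$, constructed in \cite{Br1} from ideas of Kudla--Millson \cite{KM} and Bergeron--Charollois--Garc\'ia \cite{BCG}. The lift $\Ecal_\varphi$ depends on a $\Gamma$-invariant Schwartz function $\varphi$ on $(V\oplus V^*)\otimes\A_f$. For $\Gamma=\Gamma(N)$ and $l>0$, its $l$-th Fourier coefficient is
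\begin{equation}\label{coefficients}
a_l(\Ecal_\varphi(Z))=\sum_{(v,\xi)\in\Gamma\backslash\{\xi(v)=l\}}\pm\,\varphi(v,\xi)\,\big\langle Z,[D_{(\Q v,\ker\xi)}]\big\rangle ,
\end{equation}
where the signs come from the orientations.

For $n=2$, the modular symbols span $H^1(\Gamma;\C)$ by Manin's theorem. For large $n$, it is not clear how much of the cohomology they account for. This is the analogue for $\SL_n$ of the Hodge-type problem solved by Bergeron--Millson--Moeglin \cite{BMM} for orthogonal groups, and it is the subject of this paper.

\subsection{Modular symbols generate the cohomology}
For $n\geq 5$, we put
\[
\nu(n)\coloneqq 2n-5\quad (n\neq 6,8),\qquad \nu(6)\coloneqq 6,\qquad \nu(8)\coloneqq 10 .
\]
In all cases $\nu(n)>n-1$.

\begin{thm}\label{main}
Let $n\geq 5$.
\begin{enumerate}
\item For every $\Gamma\subseteq \SL_n(\Z)$ of finite index and every $k<\nu(n)$, the space $H^k(\Gamma;\C)$ is spanned by $\Lambda^k$ and by the products $\beta\cup[D_s]$, where $\beta\in\Lambda^{k-n+1}$ and $s$ has genus $1$.
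\item For $\Gamma$ small enough, the space $H^{\nu(n)}(\Gamma;\C)$ is not contained in the ring generated by the invariant forms and the modular symbols of all genera.
\end{enumerate}
\end{thm}

The proof also gives the structure of these spaces. We will see that $\Lambda^{n-1}$ injects into $H^{n-1}(\Gamma;\C)$, and we denote the quotient by $H_{\mathrm{un}}(\Gamma)$.

\begin{thm}\label{structure}
For $n\geq5$ and $k<\nu(n)$, we have
\[
H^k(\Gamma;\C)\cong\Lambda^k\oplus\big(\Lambda^{k-n+1}\otimes H_{\mathrm{un}}(\Gamma)\big).
\]
The space $H_{\mathrm{un}}(\Gamma)$ is described by modular forms of weight $n$, as in Proposition~\ref{first degree}. In level one, its dimension is that of $M_n(\SL_2(\Z))$.
\end{thm}

Thus the first unstable cohomology of $\SL_n(\Z)$ has dimension about $n/12$ when $n$ is even, and all of it is dual to totally geodesic cycles. For the theta lift, we obtain the following injectivity statement.

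\begin{cor}\label{injective}
Let $n\geq 5$, $N\geq 3$ and $Z\in H_{n-1}(\Gamma(N);\C)$. If the classes in $\Lambda^{n-1}$ vanish on $Z$ and $\Ecal_\varphi(Z)=0$ for all $\varphi$, then $Z=0$.
\end{cor}

\subsection{Higher genus and poles of $L$-functions}
Beyond the range of Theorem~\ref{main}, it depends on an $L$-function whether a class comes from cycles. Let $1\leq g<n/2$, and let $\Sigma_g$ be the set of cuspidal automorphic representations of $\GL_{2g}(\A)$ with central character of finite order and infinitesimal character
\[
\left\{\pm\tfrac{n-1}{2},\pm\tfrac{n-3}{2},\dots,\pm\tfrac{n-2g+1}{2}\right\}.
\]
For example, $\Sigma_1$ is the set of newforms of weight $n$. We call $\sigma\in\Sigma_g$ \emph{symplectic} if the partial $L$-function $L^S(s,\sigma,\wedge^2\otimes\eta)$ has a pole at $s=1$ for some character $\eta$ of finite order. This always holds when $g=1$.

Let $\bH^k$ be the limit over all levels of the cohomology of the adelic locally symmetric space of $\GL_n$, and let $\bS_g\subseteq\bH^{g(n-g)}$ be the span of the modular symbols of genus $g$. For $\sigma\in\Sigma_g$ and a character $\chi$ of finite order, let $I(\sigma,\chi)$ be the finite part of the representation unitarily induced from $(\chi\circ\det)\otimes\sigma$ on $\GL_{n-2g}\times\GL_{2g}$. We denote by $\bH(\sigma,\chi)\subseteq\bH^{g(n-g)}$ the generalized eigenspace with the Hecke eigenvalues of $I(\sigma,\chi)$ at almost all primes.

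\begin{thm}\label{higher genus}
For $1\leq g<n/2$, we have $\bH(\sigma,\chi)\cong I(\sigma,\chi)$. If $\sigma$ is symplectic, then $\bH(\sigma,\chi)\subseteq\bS_g$. Otherwise, $\bH(\sigma,\chi)\cap\bS_g=0$.
\end{thm}

The results of \cite{BG,Br2} involve the nonvanishing of a central $L$-value. No such condition appears here, because the relevant value lies at distance $(n-2g)/2$ from the centre.

\subsection{Outline of the proof}
We compare an upper bound for the cohomology with a lower bound for the span of the cycles. The upper bound comes from Franke's filtration, together with a combinatorial estimate for the degrees in which its terms contribute. For the lower bound, we push a modular symbol into a cusp. It becomes a modular symbol with coefficients for $\GL_{2g}$, or a single point on a unipotent torus, and these can be analysed exactly. In degree $n-1$, the two bounds agree when $n$ is odd. When $n$ is even they differ by one dimension, which is accounted for by the vanishing of the Euler class.

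\subsection{Relation to other works}
The cycles $D_s$ are among the generalized modular symbols of Ash--Borel \cite{AB}, who showed that such cycles are nontrivial in suitable levels. Those of genus $1$ were used to detect flat tori by Avramidi--Nguyen Phan \cite{ANP}; see also Studenmund--Tshishiku \cite{ST}. Ash--Ginzburg--Rallis \cite{AGR} proved that cusp forms have vanishing periods over $D_s$ when $n\neq 2g$. These results give lower bounds or vanishing statements. We are not aware of an earlier spanning theorem in this setting.

For orthogonal groups, spanning theorems were proved in \cite{BMM,BLMM}, using Arthur's classification and the theta correspondence. Our argument works at the boundary instead. The principle that a special cycle restricts to a special cycle with coefficients is taken from Funke--Millson \cite{FM}. Franke's theory \cite{Fr1} was used to find the stable range by Li--Sun \cite{LS}. The summand with the Hecke eigenvalues of the constant function is studied in \cite{Fr2}, and other unstable classes of level one are constructed in \cite{Ash}. Theorem~\ref{higher genus} rests on the case $n=2g$, which is due to Friedberg--Jacquet \cite{FJ}, Ash--Ginzburg \cite{AG}, Grobner--Raghuram \cite{GR} and Sun \cite{Sun}.

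All our results concern complex coefficients, and we make no claim about torsion classes.

\section{Preliminaries on the locally symmetric space}

\subsection{The tower of congruence quotients}
Throughout, we assume $n\geq3$. We write $G=\GL_n$ and $K_\infty=\SO(n)\R_{>0}$, and a superscript $+$ indicates positive determinant. For $N\geq 3$, let $K(N)\subset G(\widehat\Z)$ be the principal congruence subgroup, and set
\[
Y_N\coloneqq G(\Q)^+\backslash X\times G(\A_f)/K(N),\qquad \bH^k\coloneqq\varinjlim_N H^k(Y_N;\C).
\]
The space $Y_N$ consists of $\phi(N)$ copies of $\Gamma(N)\backslash X$, indexed by the determinant modulo $N$. The representation $\bH^k$ of $G(\A_f)$ is admissible, and its $K(N)$-invariants are $H^k(Y_N;\C)$. The ring $\bH^0$ is spanned by the characters $\chi\circ\det$, with $\chi$ of finite order.

Every subrepresentation of $\bH^k$ is the direct sum of its generalized eigenspaces for the Hecke operators at almost all primes. By \cite{JS2}, the eigenvalues of an induced representation determine its cuspidal support.

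\subsection{Invariant forms}
Let $\Omega^\bullet\cong H^\bullet(\mathrm{SU}(n)/\SO(n);\C)$ be the algebra of $\SL_n(\R)$-invariant forms on $X$. In degrees at most $2n-2$, we have
\begin{equation}\label{invariant forms}
\Omega^\bullet=\Lambda^\bullet\quad(n\text{ odd}),\qquad \Omega^\bullet=\Lambda^\bullet\oplus e\Lambda^\bullet\quad(n\text{ even}),
\end{equation}
where $e\in\Omega^n$ is the Euler form and $e\Lambda^\bullet$ is free over $\Lambda^\bullet$ in this range; see \cite{Bo}. By a theorem of Sullivan \cite{Su}, the class of $e$ in $H^n(\SL_n(\Z);\C)$ is zero.

\subsection{Modular symbols}
Let $s=(A,B)$ be a splitting. For $z\in X$, the orthogonal complement of $B_\R$ is the graph of a linear map $A_\R\to B_\R$. This defines a map $X\to\Hom(A,B)_\R$ whose zero set is $D_s$. It is a submersion, since the unipotent group $\Hom(V/B,B)_\R$ acts on the target by translations. An orientation of $\Hom(A,B)_\R$ therefore co-orients $D_s$. The stabilizer of $s$ in $\Gamma(N)$ has determinant $1$ on $A$ and on $B$, so it preserves this co-orientation.

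Let $p_s$ be the projector onto $A$ along $B$. The following observation will be used twice:
\begin{equation}\label{projector}
\text{if $z\in D_s$, then $p_s$ does not increase lengths measured with $z$.}
\end{equation}
As $s$ runs over a $\Gamma(N)$-orbit, the matrices $p_s$ have a common denominator. By \eqref{projector}, only finitely many of the corresponding $D_s$ meet a given compact set. Intersection with this family defines the class $[D_s]\in H^{g(n-g)}(\Gamma(N);\C)$.

A subgroup $\Gamma$ of finite index contains some $\Gamma(N)$, by the congruence subgroup property. We define its modular symbols by transfer from $\Gamma(N)$. Up to a nonzero scalar, they do not depend on $N$.

Let $\bS_g\subseteq\bH^{g(n-g)}$ be the span of the symbols of genus $g$ on all components of all the $Y_N$. The pullback of a symbol to a finite cover is a sum of symbols, and its transfer is a multiple of a symbol. Hence $\bS_g$ is stable under $G(\A_f)$, and $\bS_g^{K(N)}$ is spanned by the symbols on $Y_N$. The space $\bS_g$ is also stable under multiplication by $\bH^0$.

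\subsection{Cohomology of the boundary}\label{boundary}
Let $W=\langle e_1,\dots,e_r\rangle$, $\overline V=V/W$ and $m=n-r$. The stabilizer of $W$ is a parabolic subgroup $P=MU$, with $M=\GL_r\times\GL_m$ and $U=\Hom(\overline V,W)$. Restriction to the corresponding boundary stratum is a map of $G(\A_f)$-modules
\begin{equation}\label{restriction}
\bH^k\longrightarrow\bigoplus_j\Ind_{P(\A_f)}^{G(\A_f)}\bH^{k-j}\big(M,{\textstyle\bigwedge^j}\ufr^*\big),\qquad \ufr^*=\overline V\otimes W^*;
\end{equation}
see \cite[Chapter 4]{HR}. Here the induction is not normalized, and $\bH^\bullet(M,-)$ is the cohomology of the tower $M(\Q)^+\backslash X_r\times X_m\times M(\A_f)$. We will use two components of \eqref{restriction}.

The first is the summand $k=j=n-1$, for $r=1$ and for $r=n-1$. We denote the sum of these two maps by
\[
\partial\colon\bH^{n-1}\longrightarrow\bT .
\]
Concretely, each $\Gamma(N)$-class of rational lines or hyperplanes $L\subset V$ gives an $(n-1)$-torus $T_L$ in $\Gamma(N)\backslash X$, namely an orbit of the unipotent radical of the stabilizer of $L$. The map $\partial$ records the periods over these tori, on every component of $Y_N$. Their volume tends to $0$ in the cusp, so $\partial$ vanishes on invariant forms.

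For the second component, we take $m=2g$. Let $E$ be the representation of $\GL(\overline V)$ with highest weight $(r,\dots,r,0,\dots,0)$, where $r$ occurs $g$ times. Then $(\det W)^{-g}\otimes E$ is a summand of $\bigwedge^{gr}\ufr^*$. For any $g$-dimensional subspace $\overline A\subset\overline V$, it is generated by a basis vector
\[
v_{\overline A}\in{\textstyle\bigwedge^{gr}}(\overline A\otimes W^*).
\]
The cuspidal cohomology of $\GL_m$ with coefficients in $E$ comes from the representations in $\Sigma_g$, twisted by a fixed power of $|\det|$. It lies in degrees $g^2,\dots,g^2+g-1$. In the two extreme degrees, each $\sigma$ occurs once with each sign under $\mathrm{O}(m)/\SO(m)$; see \cite{Cl} or \cite[Section 3]{GR}.

We keep the classes that have degree $0$ along $X_r$ and are cuspidal of degree $g^2$ along $X_m$. Once a character $\chi$ of $\GL_r$ is fixed, invariance under $\mathrm{S}(\mathrm{O}(r)\times\mathrm{O}(m))$ selects exactly one of the two signs. We obtain maps
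\[
\rho_{\sigma,\chi}\colon\bH^{g(n-g)}\longrightarrow I(\sigma,\chi).
\]
The targets are irreducible, by Bernstein's theorem on unitary induction \cite{Be}.

\subsection{Periods along the boundary}
Let $J=U\rtimes\GL_m$ be the subgroup fixing $W$ pointwise, still with $m=2g$. Let $\omega$ be a cuspidal class of $\GL_m$ of degree $g^2+g-1$, with coefficients in $E^\vee$, that belongs to $\sigma^\vee$. Given $c\in\bH^{g(n-g)}$, we restrict it to $J$, take the component in $\bH^{g^2}(\GL_m,E)$, and pair the result with $\omega$. We call this number $\ell_\omega(c)$. Equivalently, we evaluate $\sum_\chi\rho_{\sigma,\chi}(c)$ at $1\in G(\A_f)$ and pair with $\omega$.

\begin{lem}\label{test}
\begin{enumerate}
\item If $c$ is invariant under $\GL_r(\widehat\Z)$ and $\ell_\omega(c)\neq0$, then $\rho_{\sigma,1}(c)\neq0$.
\item If $\rho_{\sigma,\chi}$ is nonzero on a subrepresentation of $\bH^{g(n-g)}$, then so is $\ell_\omega$ for some $\omega$.
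\end{enumerate}
\end{lem}
\begin{proof}
The group $\GL_r(\widehat\Z)$ acts on the value $\rho_{\sigma,\chi}(c)(1)$ through $\chi\circ\det$, and $\chi$ is determined by its restriction to $\widehat\Z^\times$. This gives the first claim. For the second, we translate $c$ so that $\rho_{\sigma,\chi}(c)(1)\neq0$, and project it to the $(\chi\circ\det)$-eigenspace of $\GL_r(\widehat\Z)$. The claim then follows from Poincar\'e duality on cuspidal cohomology.
\end{proof}

\section{Eisenstein cohomology in low degree}

\subsection{Franke's filtration}\label{franke}
Let $\Acal$ be the space of automorphic forms on $\R_{>0}G(\Q)\backslash G(\A)$ with the generalized infinitesimal character of the trivial representation. We abbreviate $H^k(\mathfrak g,K_\infty;-)$ to $H^k(-)$. By \cite[Theorem 18]{Fr1}, we have $\bH^k=H^k(\Acal)$. By \cite[Theorem 14]{Fr1}, the module $\Acal$ has a finite filtration whose graded pieces are direct sums of \emph{terms}
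\begin{equation}\label{term}
\Ind_{R(\A)}^{G(\A)}\big(\Pi\otimes e^{\lambda}\otimes\C[\mathfrak a_R^G]\big).
\end{equation}
Here the induction is normalized, and the data are as follows:
\begin{itemize}
\item $R$ is a standard parabolic subgroup with Levi factor $M_R=\GL_{n_1}\times\dots\times\GL_{n_t}$;
\item $\Pi=\Pi_1\otimes\dots\otimes\Pi_t$ lies in the discrete spectrum of $M_R$ and is trivial on $\R_{>0}^t$;
\item $\lambda=(\lambda_1\geq\dots\geq\lambda_t)$ is real, and $\sum n_i\lambda_i=0$.
\end{itemize}
Each triple is counted once up to permutation of its blocks. If some permutations fix the triple, one takes coinvariants under them, which gives a direct summand of \eqref{term}. The terms with $\lambda=0$ form the first step of the filtration, which is a submodule of $\Acal$.

By Shapiro's lemma and Kostant's theorem, the cohomology of \eqref{term} in degree $k$ is
\begin{equation}\label{kostant}
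\Ind_{R(\A_f)}^{G(\A_f)}\Big(H^{k-\ell(w)}\big(\mathfrak m_R^0,\SO(n)\cap M_R(\R);\Pi_\infty\otimes F_w\big)\otimes\Pi_f\otimes e^\lambda\Big);
\end{equation}
see \cite[III.3.3]{BW} and \cite[Section 7.4]{Fr1}. Here $\mathfrak m_R^0=\bigoplus\mathfrak{sl}_{n_i}$. The Kostant representative $w$ amounts to an ordered partition
\[
\left\{\tfrac{n-1}2,\tfrac{n-3}2,\dots,\tfrac{1-n}2\right\}=S_1\sqcup\dots\sqcup S_t,\qquad |S_i|=n_i ,
\]
and $F_w$ has infinitesimal character $(S_1,\dots,S_t)$. If $c_i$ is the mean of $S_i$, then $\lambda_i=-c_i$. Therefore
\begin{equation}\label{length}
c_1\leq\dots\leq c_t,\qquad \ell(w)=\#\{(x,y)\in S_i\times S_j\mid i<j,\ x<y\}.
\end{equation}

\subsection{A lower bound for the degree}
Suppose that \eqref{kostant} is nonzero. Then each $\Pi_{i,\infty}$ is unitary and cohomological. By \cite{Sp,VZ}, it is attached to a $\theta$-stable Levi subgroup $\GL_{a_i}(\R)\times\prod_j\GL_{b_{ij}}(\C)$ of $\GL_{n_i}(\R)$, where $a_i\geq 0$. The set $S_i$ is symmetric about $c_i$. It is a disjoint union of \emph{intervals}, by which we mean progressions of step $1$. One of them is \emph{central}, with length $a_i$ and centre $c_i$. The others come in pairs of length $b_{ij}$, exchanged by the symmetry.

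The lowest degree in which $\Pi_{i,\infty}$ has cohomology is
\begin{equation}\label{VZ}
\frac12\Big(\frac{n_i(n_i+1)}2-\frac{a_i(a_i+1)}2-\sum_jb_{ij}^2\Big)=\frac12\Big(N_i+\sum_jb_{ij}\Big),
\end{equation}
where $N_i$ counts the unordered pairs in $S_i$ that lie in different intervals.

\begin{lem}\label{degree}
Put $b=\sum_{i,j}b_{ij}$. If a term has cohomology in degree $k$, then
\[
k\geq\sum_{i<j}a_ia_j+b(n-b)-\sum_{i,j}\binom{b_{ij}}2 .
\]
\end{lem}
\begin{proof}
Fix $i<j$. Since $c_i\leq c_j$, the involution $(x,y)\mapsto(2c_i-x,2c_j-y)$ of $S_i\times S_j$ sends pairs with $x>y$ to pairs with $x<y$. It preserves the product of the two central intervals. These intervals are disjoint, so all the $a_ia_j$ pairs in their product satisfy $x<y$. Hence $S_i\times S_j$ contributes at least $\frac12(n_in_j+a_ia_j)$ to $\ell(w)$. Adding \eqref{VZ}, we find
\[
2k\geq N'+b+\sum_{i<j}a_ia_j,
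\]
where $N'$ counts all unordered pairs that lie in different intervals. We have
\[
N'=\sum_{i<j}a_ia_j+2b(n-2b)+2b^2-\sum_{i,j}b_{ij}^2,
\]
and the lemma follows.
\end{proof}

\subsection{The terms of low degree}

\begin{prop}\label{list}
Let $n\geq5$. A term that has cohomology in some degree $k<\nu(n)$ is of one of the following types.
\begin{enumerate}
\item[(0)] $R=G$, and $\Pi$ is a character.
\item[(I)] $M_R=\GL_{n-2}\times\GL_2$, $\lambda=0$ and $\Pi=(\chi\circ\det)\otimes\sigma$ with $\sigma\in\Sigma_1$.
\item[(II)] $R$ is the stabilizer of a line or of a hyperplane, $\Pi$ is a character and $\ell(w)=n-1$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $b\geq2$. Lemma~\ref{degree} gives $k\geq f(b)\coloneqq b(n-b)-\binom b2$. The function $f$ is concave, and $f(2)=2n-5$. At the other endpoint $b=\lfloor n/2\rfloor$, the difference $f(b)-f(2)$ equals $\frac12(b-2)(b-5)$ for even $n$ and $\frac12(b-2)(b-3)$ for odd $n$. Hence the minimum of $f$ is $\nu(n)$, and this case does not occur.

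If $b=0$, then every $\Pi_{i,\infty}$ is one-dimensional, so every $\Pi_i$ is a character. We have $\sum_{i<j}n_in_j\leq k<2n-4$. This leaves only the partitions $(n)$, $(1,n-1)$ and $(n-1,1)$, which give the types (0) and (II).

Finally, let $b=1$. If two of the $a_i$ are nonzero, then $k\geq(n-3)+(n-1)$, which is excluded. So there is a single central interval, of length $n-2$, and $t\leq2$.

Assume that $t=1$. Then $\Pi_\infty$ is unitarily induced from a character of $\GL_{n-2}(\R)$ and a discrete series of $\GL_2(\R)$. Its largest Langlands exponent is $(n-3)/2$. By \cite{MW}, the representation $\Pi$ is built from $l$ shifted copies of a unitary cuspidal representation, for some $l$ dividing $n$. Unitary generic representations have exponents in $(-\frac12,\frac12)$, so $l=n-2$. This is impossible for $n\geq5$.

Hence $t=2$. One block carries a character of $\GL_{n-2}$, and the other a cuspidal representation $\sigma$ of $\GL_2$. The set attached to $\sigma$ is the complement of an interval. If it consists of the two largest or the two smallest elements, then $\ell(w)=2n-4$ by \eqref{length}, which is excluded. So it is $\{\pm\frac{n-1}2\}$, and the term has type (I).
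\end{proof}

\begin{lem}\label{free}
Let $n\geq5$, and let $\mathcal M$ be a term of type (I) or (II). For $k<\nu(n)$, the cup product
\[
\Lambda^{k-n+1}\otimes H^{n-1}(\mathcal M)\longrightarrow H^k(\mathcal M)
\]
is an isomorphism. In type (I), we have $H^{n-1}(\mathcal M)\cong I(\sigma,\chi)$. The sum of the $H^{n-1}(\mathcal M)$ over the terms of type (II) is isomorphic to $\bT$.
\end{lem}
\begin{proof}
Let $r\in\{n-2,n-1\}$ be the size of the large block. In type (I), we have $\ell(w)=n-2$, and $\sigma_\infty$ has cohomology only in degree $1$. So in both types, the large block contributes to \eqref{kostant} the space of invariant forms of degree $k-n+1$ on $X_r$. This degree is less than $r$, so by \eqref{invariant forms} the space is $\Lambda^{k-n+1}$. The group $\mathrm O(r)$ acts trivially on it.

The isomorphism \eqref{kostant} comes from restriction to $R$ and the Hochschild--Serre spectral sequence of its unipotent radical, both of which respect cup products. An invariant form on $X$ therefore acts through its restriction to $M_R$. The class $\beta_{4j+1}$ restricts to the class of the same name on $X_r$, which proves the first claim. The others follow by comparing \eqref{kostant} for $k=n-1$ with Section~\ref{boundary}.
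\end{proof}

\subsection{Classes attached to cusp forms}

\begin{prop}\label{eisenstein}
Let $1\leq g<n/2$ and $\sigma\in\Sigma_g$. Then $\rho_{\sigma,\chi}$ restricts to an isomorphism $\bH(\sigma,\chi)\to I(\sigma,\chi)$.
\end{prop}
\begin{proof}
Consider a term with the Hecke eigenvalues of $I(\sigma,\chi)$. By \cite{JS2,MW}, one of its blocks carries $\sigma$ with exponent $0$, and the others carry characters. So $b=g$, and all the $b_{ij}$ are equal to $1$. By Lemma~\ref{degree}, it contributes in degree $g(n-g)$ only if there is a single block with a character. Only one term has this property, and it contributes one copy of $I(\sigma,\chi)$. Thus $\bH(\sigma,\chi)$ is either zero or isomorphic to $I(\sigma,\chi)$. It remains to show that $\rho_{\sigma,\chi}\neq0$.

Let $P$ be as in Section~\ref{boundary} with $m=2g$, and let $f$ be a vector in the representation induced from $(\chi\circ\det)\otimes\sigma$. Its Eisenstein series is holomorphic at $\lambda=0$, since this point lies on the unitary axis. In the range of convergence, the constant term along $P$ is a sum over $P\backslash G/P$. The double cosets are indexed by $j=\dim\big(W/(W\cap\gamma W)\big)$.

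The term $j=0$ is $f$. The terms with $0<j<m$ vanish, because $\sigma$ is cuspidal. If the term $j=m$ occurs, then $\GL_m$ acts on it through a character. Hence the projection of the constant term to the cusp forms on $\GL_m$ is $f$, and this identity persists at $\lambda=0$. On automorphic forms, the map \eqref{restriction} is induced by the constant term. So the Eisenstein series defines a section of $\rho_{\sigma,\chi}$.
\end{proof}

\section{Restriction of modular symbols to the boundary}

\subsection{Pushing a symbol into a cusp}
Let $W$ be as in Section~\ref{boundary}, with any $0<r<n$. Put $\Gamma=\Gamma(N)$ and $\Gamma_J=\Gamma\cap J(\Q)$. We fix an inner product $q_0$ on $W_\R$ for which $W$ has no nontrivial orthogonal decomposition into rational subspaces. This excludes only countably many proper subvarieties.

Let $X_J\cong U(\R)\times X_m$ be the set of pairs $(W',\bar z)$, where $W'$ is a complement to $W_\R$ and $\bar z$ is an inner product of determinant $1$ on $\overline V_\R$. For $y>0$, we define $\iota_y(W',\bar z)\in X$ as the orthogonal sum of $q_0$ on $W_\R$ and $y\bar z$ on $W'\cong\overline V_\R$. The maps $\iota_y$ are $\Gamma_J$-equivariant, and each of them induces the restriction $H^\bullet(\Gamma;\C)\to H^\bullet(\Gamma_J;\C)$.

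If $s=(A,B)$ is a splitting with $W\subseteq B$, then it induces a splitting $\bar s=(\overline A,\overline B)$ of $\overline V$. The set
\begin{equation}\label{DJ}
D_s^J\coloneqq\iota_y^{-1}(D_s)=\{(W',\bar z)\mid A_\R\subseteq W',\ \bar z\in D_{\bar s}\}
\end{equation}
does not depend on $y$. The map $\iota_y$ is transverse to $D_s$, because $J$ contains the unipotent group $\Hom(V/B,B)$. The same holds when $W\subseteq A$, with $A$ and $B$ exchanged.

\begin{prop}\label{push}
For any splitting $s_1$, the restriction of $[D_{s_1}]$ to $\Gamma_J$ is the finite sum $\sum_s[D_s^J]$. Here $s$ runs over the $\Gamma_J$-orbits of splittings in $\Gamma s_1$ with $W\subseteq B$ or $W\subseteq A$.
\end{prop}
\begin{proof}
It is enough to compare the two sides on a cycle in $\Gamma_J\backslash X_J$. We lift this cycle to a chain contained in a compact set $C\subset X_J$. Let $d$ be a common denominator of the $p_s$ with $s\in\Gamma s_1$, and suppose that $D_s$ contains a point $z\in\iota_y(C)$.

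By \eqref{projector}, for $i\leq r$ the integral vector $d\,p_se_i$ has length at most $d\,|e_i|_{q_0}$. On the other hand, an integral vector outside $W$ has length at least $\varepsilon\sqrt y$, where $\varepsilon>0$ depends only on $C$. For large $y$, it follows that $p_s$ preserves $W$. Its restriction to $W$ is a rational projector which is orthogonal for $q_0$, so it is $0$ or $1$. Hence $W\subseteq B$ or $W\subseteq A$, and the formula follows from \eqref{DJ}.

It remains to see that the sum is finite. The projectors of $\overline V$ with denominator $d$ form finitely many $\SL_m(\Z)$-orbits. For each of them, the lifts with denominator $d$ that act on $W$ by $0$ or $1$ form finitely many $U(\Z)$-orbits.
\end{proof}

For the standard splitting $s_0=(A_0,B_0)$, with $B_0=\langle e_1,\dots,e_{n-g}\rangle$ and $A_0=\langle e_{n-g+1},\dots,e_n\rangle$, the sum has only one term.

\begin{lem}\label{single}
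If $r\leq n-g$, then the restriction of $[D_{s_0}]$ to $\Gamma_J$ is $[D_{s_0}^J]$.
\end{lem}
\begin{proof}
Let $\gamma\in\Gamma$. Reduction modulo $N$ shows that $W\not\subseteq\gamma A_0$. Suppose that $W\subseteq\gamma B_0$. The vectors $\gamma^{-1}e_1,\dots,\gamma^{-1}e_r$ are then part of a basis of $B_0\cap\Z^n$, and they are congruent to $e_1,\dots,e_r$ modulo $N$. We claim that there is an element $\delta\in\Gamma\cap\SL(B_0)$ with $\delta e_i=\gamma^{-1}e_i$ for $i\leq r$.

If $r=n-g$, we take $\delta=\gamma^{-1}|_{B_0}$. Its determinant is $\pm1$ and congruent to $1$ modulo $N$, so it is $1$. If $r<n-g$, we first find $\delta_0\in\SL_{n-g}(\Z)$ with the required values. Modulo $N$, it lies in the subgroup fixing $e_1,\dots,e_r$. This subgroup is an extension of $\SL_{n-g-r}$ by a vector group, so its $\Z/N\Z$-points lift to $\Z$. We correct $\delta_0$ by such a lift.

Now $\gamma\delta\in\Gamma_J$ and $\gamma s_0=\gamma\delta s_0$, so there is only one orbit.
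\end{proof}

\subsection{Periods over unipotent tori}
Put $\epsilon_n=1$ if $n$ is even, and $\epsilon_n=0$ if $n$ is odd.

\begin{prop}\label{tori}
The subspace $\partial\big(\bS_1^{K(N)}\big)$ has codimension at most $\epsilon_n\phi(N)$ in $\bT^{K(N)}$.
\end{prop}
\begin{proof}
We work on one component of $Y_N$. Call a splitting $s=(A,B)$ of genus $1$ unimodular if it is an $\SL_n(\Z)$-translate of $s_0$. When $r=n-1$, the cycle $D_{s_0}^J$ is a single point of the torus $T_W$. By Proposition~\ref{push} and Lemma~\ref{single}, a unimodular symbol $[D_s]$ therefore has period $\pm1$ over $T_B$, and period $0$ over the tori of the other classes of hyperplanes. The automorphism $\gamma\mapsto{}^t\gamma^{-1}$ exchanges lines and hyperplanes. So $[D_s]$ also has period $\pm1$ over $T_A$, and period $0$ over the tori of the other classes of lines.

Let $\mathcal N$ be the space of formal combinations $\sum_Lx_LT_L$ on which all unimodular symbols vanish. We have to show that $\dim\mathcal N\leq\epsilon_n$. Its elements satisfy $x_A=\pm x_B$ for each unimodular splitting.

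Consider the graph whose vertices are the lines and hyperplanes, and whose edges are the unimodular splittings. The group $\SL_n(\Z)$ is transitive on the edges, and it is generated by the stabilizers of $A_0$ and $B_0$. Hence the graph is connected. An element of $\mathcal N$ is thus determined by $x_{A_0}$, and $\dim\mathcal N\leq1$.

Since $\SL_n(\Z)$ is perfect, it acts trivially on $\mathcal N$. The element $\mathrm{diag}(-1,1,\dots,1,-1)$ fixes $A_0$ and acts on $\Hom(V/A_0,A_0)$ with determinant $(-1)^n$. For odd $n$, it reverses the orientation of $T_{A_0}$, which forces $x_{A_0}=0$.
\end{proof}

\subsection{Periods of cusp forms}
We now take $m=2g$. The quotient $\Gamma_J\backslash X_J$ is a flat torus bundle over $\overline\Gamma\backslash X_m$, where $\overline\Gamma\subset\SL_m(\Z)$ is the principal congruence subgroup of level $N$.

Let $s$ be a splitting of genus $g$ with $W\subseteq B$. By \eqref{DJ}, the cycle $D_s^J$ fibres over $D_{\bar s}$, and its fibres are cosets of $\Hom(\overline V/\overline A,W)_\R$. They project to subtori of codimension $gr$, whose dual class is a nonzero multiple of $v_{\overline A}$. Integrating along the fibres, we find
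\begin{equation}\label{fibre}
\ell_\omega\big([D_s^J]\big)=\kappa_s\int_{\overline\Gamma_{\bar s}\backslash D_{\bar s}}\langle\omega,v_{\overline A}\rangle,\qquad\kappa_s\neq0,
\end{equation}
where $\kappa_s$ depends only on $s$ and $N$. The integral converges because $\omega$ decays rapidly. If instead $W\subseteq A$, then the fibres have codimension $(n-g)r\neq gr$, and $\ell_\omega([D_s^J])=0$.

The integrals in \eqref{fibre} are linear periods on $\GL_{2g}$. For $u_1,u_2\in\widehat\Z^\times$, let $h(u_1,u_2)$ be the diagonal matrix that multiplies $e_n$ by $u_1$ and $e_{r+1}$ by $u_2$. For $\omega$ of level $N$, let $\mathcal P(\omega;u_1,u_2)$ be the integral of $\langle\omega,v_{\overline A_0}\rangle$ over $\overline\Gamma_{\bar s_0}\backslash D_{\bar s_0}\times\{h(u_1,u_2)\}$. For two characters $\chi_1,\chi_2$ modulo $N$, we set
\[
\mathcal P(\omega;\chi_1,\chi_2)\coloneqq\sum_{u_1,u_2\in(\Z/N\Z)^\times}\chi_1(u_1)\chi_2(u_2)\,\mathcal P(\omega;u_1,u_2).
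\]

\begin{prop}[\cite{FJ,JS3,GR,Sun}]\label{linear}
Let $\sigma\in\Sigma_g$, and let $\chi_1,\chi_2$ have finite order. The period $\mathcal P(\omega;\chi_1,\chi_2)$ is nonzero for some $N$ and some $\omega$ belonging to $\sigma^\vee$ if and only if $L^S(s,\sigma,\wedge^2\otimes(\chi_1\chi_2)^{-1})$ has a pole at $s=1$.
\end{prop}
\begin{proof}
We explain how to read this off from the references. The group $\GL(\overline A_0)\times\GL(\overline B_0)$ acts on $v_{\overline A_0}$ by $(\det h_1)^r$. So $\mathcal P(\omega;\chi_1,\chi_2)$ is the adelic period of a cusp form in $\sigma^\vee$ against the character
\[
\chi_1(\det h_1)\,\chi_2(\det h_2)\,\left|\frac{\det h_1}{\det h_2}\right|^{s_*-\frac12},\qquad\text{where } \left|s_*-\tfrac12\right|=\tfrac r2 .
\]
By \cite[Section 2]{FJ}, this period vanishes unless $\sigma^\vee$ has a Shalika model with character $(\chi_1\chi_2)^{-1}$. By \cite{JS3}, the existence of this model is equivalent to the stated pole.

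Assume that the model exists. The point $s_*$ is critical, and is in fact an endpoint of the critical range. Then the main identity of \cite[Section 6]{GR} shows that, for a suitable $\omega$, the period is a nonzero multiple of $L(s_*,\sigma^\vee\otimes\chi_1)$. The nonvanishing of the archimedean factor is proved in \cite{Sun}. Since $r\geq1$, we have $s_*\geq1$ or $s_*\leq0$. The $L$-value is therefore nonzero, by \cite{JS1} and the functional equation.
\end{proof}

Theorem~\ref{main} needs only the case $g=1$. There the proposition reduces to the classical fact that $\int_0^{i\infty}f(z)\,dz$ and $\int_0^{i\infty}f(z)z^{n-2}dz$ are nonzero for a newform $f$ of weight $n\geq3$.

\subsection{Proof of Theorem~\ref{higher genus}}
The first statement is Proposition~\ref{eisenstein}.

Suppose that $\bH(\sigma,\chi)\cap\bS_g\neq0$. By Proposition~\ref{eisenstein} and Lemma~\ref{test}, some $\ell_\omega$ is nonzero on a modular symbol. By Proposition~\ref{push}, one of the integrals \eqref{fibre} is then nonzero. We move $\bar s$ to $\bar s_0$ by an element of $\GL_m(\Q)^+$, replace $\omega$ by a translate and increase $N$. This gives a nonzero $\mathcal P(\omega;u_1,u_2)$, hence a nonzero $\mathcal P(\omega;\chi_1,\chi_2)$. By Proposition~\ref{linear}, the representation $\sigma$ is symplectic.

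Conversely, suppose that $\sigma$ is symplectic. We can then apply Proposition~\ref{linear} with $\chi_2=1$. After translating $\omega$ by some $h(u_1,1)$, we obtain
\begin{equation}\label{nonzero}
\sum_{u\in(\Z/N\Z)^\times}\mathcal P(\omega;1,u)\neq0 .
\end{equation}
The elements $h(1,u)$ lie in $J(\widehat\Z)$, and they represent the components of $Y_N$. Let $c\in\bS_g$ be the sum of the classes of the cycles $D_{s_0}\times\{h(1,u)\}$.

Put $H=\SL(A_0)\times\GL(B_0)$. By strong approximation, $c$ is the class of the cycle
\[
H(\Q)^+\backslash D_{s_0}\times H(\A_f)/(H(\A_f)\cap K(N)).
\]
So $c$ is invariant under $H(\widehat\Z)$, and in particular under $\GL_r(\widehat\Z)$. By Lemma~\ref{single} and \eqref{fibre}, the number $\ell_\omega(c)$ is a nonzero multiple of \eqref{nonzero}. Lemma~\ref{test} gives $\rho_{\sigma,1}(c)\neq0$.

It follows that the component of $c$ in $\bH(\sigma,1)$ is nonzero. This component belongs to $\bS_g$, and $\bH(\sigma,1)$ is irreducible, so $\bH(\sigma,1)\subseteq\bS_g$. Finally, $\sigma\otimes\chi^{-1}$ is also symplectic, and multiplication by $\chi\circ\det$ maps $\bH(\sigma\otimes\chi^{-1},1)$ onto $\bH(\sigma,\chi)$. \qed

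\section{Spanning the cohomology}

From now on we assume $n\geq5$. Let $\Acal_0\subset\Acal$ be the span of the characters, which is the sum of the terms of type (0). We put $\bQ^k\coloneqq H^k(\Acal/\Acal_0)$. There is a long exact sequence
\begin{equation}\label{les}
\cdots\longrightarrow\Omega^k\otimes\bH^0\longrightarrow\bH^k\longrightarrow\bQ^k\xrightarrow{\ \delta\ }\Omega^{k+1}\otimes\bH^0\longrightarrow\cdots,
\end{equation}
whose maps commute up to sign with multiplication by $\Lambda^\bullet$. Let
\[
0=F_0\subseteq F_1\subseteq\dots\subseteq F_p=\Acal/\Acal_0
\]
be the filtration induced by that of Section~\ref{franke}. Its graded pieces consist of the terms that are not of type (0).

\subsection{The first unstable degree}
By Proposition~\ref{list} and Lemma~\ref{free}, we have $\bQ^k=0$ for $k<n-1$. In particular, $\Lambda^{n-1}\otimes\bH^0$ injects into $\bH^{n-1}$. Let $\bH_{\mathrm{un}}$ be the quotient, which is also the kernel of $\delta$ on $\bQ^{n-1}$.

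\begin{prop}\label{first degree}
\begin{enumerate}
\item The map $\bS_1\to\bH_{\mathrm{un}}$ is surjective.
\item The maps $\rho_{\sigma,\chi}$ and $\partial$ induce an isomorphism
\[
\bH_{\mathrm{un}}\cong\bigoplus_{\sigma\in\Sigma_1,\ \chi}I(\sigma,\chi)\ \oplus\ \partial(\bS_1),
\]
and $\bT/\partial(\bS_1)$ is zero for odd $n$ and isomorphic to $\bH^0$ for even $n$.
\item The image $\delta(\bQ^{n-1})$ is zero for odd $n$ and equal to $e\otimes\bH^0$ for even $n$.
\item The maps $H^{n-1}(F_i)\to H^{n-1}(F_i/F_{i-1})$ are surjective.
\end{enumerate}
\end{prop}
\begin{proof}
We count dimensions of invariants under $K=K(N)$. Put
\[
d\coloneqq\sum_{\sigma,\chi}\dim I(\sigma,\chi)^K+\dim\bT^K .
\]
This is finite, since only finitely many pairs $(\sigma,\chi)$ contribute. Proposition~\ref{list} and Lemma~\ref{free} give
\begin{equation}\label{upper}
\dim(\bQ^{n-1})^K\leq\sum_i\dim H^{n-1}(F_i/F_{i-1})^K=d .
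\end{equation}

The maps $\rho_{\sigma,\chi}$ and $\partial$ vanish on $\Lambda^{n-1}\otimes\bH^0$, so they factor through $\bH_{\mathrm{un}}$. By Theorem~\ref{higher genus}, each $\rho_{\sigma,\chi}$ maps $\bS_1$ onto $I(\sigma,\chi)$. The Hecke eigenvalues of the various $I(\sigma,\chi)$ differ from each other and from those in $\bT$. Hence $\bS_1$ maps onto $\bigoplus I(\sigma,\chi)\oplus\partial(\bS_1)$. If $\bS_1'$ is the image of $\bS_1$ in $\bH_{\mathrm{un}}$, then Proposition~\ref{tori} gives
\begin{equation}\label{lower}
\dim\bH_{\mathrm{un}}^K\geq\dim(\bS_1')^K\geq\sum_{\sigma,\chi}\dim I(\sigma,\chi)^K+\dim\partial(\bS_1)^K\geq d-\epsilon_n\phi(N).
\end{equation}

For even $n$, Sullivan's theorem shows that $e\otimes\bH^0$ maps to zero in $\bH^n$, so it lies in the image of $\delta$. For all $n$, we thus have
\begin{equation}\label{euler}
\dim(\bQ^{n-1})^K=\dim\bH_{\mathrm{un}}^K+\dim\delta(\bQ^{n-1})^K\geq\dim\bH_{\mathrm{un}}^K+\epsilon_n\phi(N).
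\end{equation}

Therefore all the inequalities in \eqref{upper}, \eqref{lower} and \eqref{euler} are equalities. They give (4), (1) with the isomorphism in (2), and (3), respectively. They also show that the space $\mathcal N$ in the proof of Proposition~\ref{tori} has dimension exactly $\epsilon_n$.

For even $n$, comparing the constituents of $\bQ^{n-1}$ in \eqref{upper} and \eqref{euler} shows that $\bT/\partial(\bS_1)$ has the same constituents as $\bH^0$. These are distinct characters, each occurring once, so the two representations are isomorphic.
\end{proof}

In particular, a combination of modular symbols of genus $1$ is a Borel class exactly when it is killed by $\partial$ and by all the $\rho_{\sigma,\chi}$. By Proposition~\ref{push} and \eqref{fibre}, this is a finite condition on cusps and on classical modular symbols of weight $n$.

\subsection{Higher degrees}
We now prove Theorem~\ref{main}(1) and Theorem~\ref{structure}. Let $k<\nu(n)$. By Proposition~\ref{list} and Lemma~\ref{free}, we have
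\[
H^k(F_i/F_{i-1})=\Lambda^{k-n+1}\otimes H^{n-1}(F_i/F_{i-1}).
\]
By Proposition~\ref{first degree}(4), all these classes lift to $H^k(F_i)$. The same holds in degree $k-1$, so the sequences
\[
0\longrightarrow H^k(F_{i-1})\longrightarrow H^k(F_i)\longrightarrow H^k(F_i/F_{i-1})\longrightarrow0
\]
are exact. By induction on $i$, the cup product $\Lambda^{k-n+1}\otimes\bQ^{n-1}\to\bQ^k$ is an isomorphism.

Under this isomorphism, $\delta$ sends $\beta\otimes x$ to $\pm\beta\,\delta(x)$. By Proposition~\ref{first degree}(3) and \eqref{invariant forms}, its kernel is $\Lambda^{k-n+1}\otimes\bH_{\mathrm{un}}$. Its image is $e\Lambda^{k-n+1}\otimes\bH^0$ for even $n$, and zero for odd $n$. Applying this in degrees $k$ and $k-1$, we extract from \eqref{les} the exact sequence
\begin{equation}\label{final}
0\longrightarrow\Lambda^k\otimes\bH^0\longrightarrow\bH^k\longrightarrow\Lambda^{k-n+1}\otimes\bH_{\mathrm{un}}\longrightarrow0 .
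\end{equation}
The second map sends $\beta\cup c$ to $\beta\otimes c$, for $c\in\bH^{n-1}$. By Proposition~\ref{first degree}(1), we conclude that
\[
\bH^k=\Lambda^k\cdot\bH^0+\Lambda^{k-n+1}\cdot\bS_1 .
\]

Taking $K(N)$-invariants and restricting to one component gives Theorem~\ref{main}(1) and the isomorphism of Theorem~\ref{structure} for $\Gamma(N)$. For a general $\Gamma$, we apply the transfer, which commutes with multiplication by Borel classes.

For $\Gamma=\SL_n(\Z)$, we take $G(\widehat\Z)$-invariants in Proposition~\ref{first degree}(2). The representation $I(\sigma,\chi)$ contributes one dimension when $\chi=1$ and $\sigma$ has level one, and nothing otherwise. There is one class of lines and one class of hyperplanes. By the proof of Proposition~\ref{tori}, their stabilizers preserve the orientations of the tori exactly when $n$ is even. So $\bT$ contributes $2\epsilon_n$ dimensions, and $\partial(\bS_1)$ contributes $\epsilon_n$. The total is
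\[
\dim S_n(\SL_2(\Z))+\epsilon_n=\dim M_n(\SL_2(\Z)).\qquad\qed
\]

\subsection{Optimality of the range}
We prove Theorem~\ref{main}(2). Put $b=n/2$ if $n\in\{6,8\}$, and $b=2$ otherwise. Choose a newform $\pi$ of weight $n-b+1$. By \cite{MW}, there is a residual representation $\Pi$ of $\GL_{2b}(\A)$ built from $b$ shifted copies of $\pi$. Its infinitesimal character consists of the $b$ largest and the $b$ smallest elements of $\{\frac{n-1}2,\dots,\frac{1-n}2\}$.

Let $\mathcal M$ be the term induced from $1\otimes\Pi$ on $\GL_{n-2b}\times\GL_{2b}$, with $\lambda=0$. By \cite{Sp,VZ}, the representation $\Pi_\infty$ has cohomology in degree $b(b+1)/2$. Both signs of $\mathrm O(2b)/\SO(2b)$ occur, since $\Pi_\infty$ is isomorphic to its twist by the sign character. By \eqref{kostant}, the term $\mathcal M$ therefore has cohomology in degree
\[
b(n-2b)+\tfrac12b(b+1)=\nu(n).
\]

As $\lambda=0$, the term $\mathcal M$ is a submodule of $\Acal$. Its cuspidal support contains at least two representations of $\GL_2$. By Proposition~\ref{list}, its Hecke eigenvalues do not occur in the cohomology of any term in a degree less than $\nu(n)$. In particular, they do not occur in $H^{\nu(n)-1}(\Acal/\mathcal M)$. Hence $H^{\nu(n)}(\mathcal M)$ injects into $\bH^{\nu(n)}$.

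On the other hand, the symbols of genus $n-1$ are the same as those of genus $1$. Any other symbol, and any product of two symbols, has degree at least $2n-4>\nu(n)$. So in degree $\nu(n)$, the ring generated over $\bH^0$ by the invariant forms and the symbols is
\[
\Omega^{\nu(n)}\cdot\bH^0+\Omega^{\nu(n)-n+1}\cdot\bS_1 .
\]
All its Hecke eigenvalues occur in $\bH^0$ or in $\bH^{n-1}$, so it does not contain $H^{\nu(n)}(\mathcal M)$. This proves the claim for some $\Gamma(N)$. By transfer, it then holds for every subgroup of finite index in $\Gamma(N)$. \qed

\subsection{Injectivity of the theta lift}
It remains to prove Corollary~\ref{injective}. Let $s=(\Q v,\ker\xi)$ be a splitting of genus $1$, with $\xi(v)=1$. The group $\SL_n$ acts transitively on the quadric $\{\xi(v)=1\}$, both over $\Q$ and over $\A_f$, with stabilizer $\SL_{n-1}$.

Let $O$ be the orbit of $(v,\xi)$ under $K(N)\cap\SL_n(\A_f)$. It is compact and open in the adelic quadric. By strong approximation for $\SL_{n-1}$, its rational points form a single $\Gamma(N)$-orbit. We choose a $\Gamma(N)$-invariant Schwartz function $\varphi$ that restricts on the quadric to the characteristic function of $O$. Then \eqref{coefficients} gives
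\[
a_1(\Ecal_\varphi(Z))=\pm\langle Z,[D_s]\rangle .
\]
So if all the lifts of $Z$ vanish, then all modular symbols of genus $1$ vanish on $Z$. By Theorem~\ref{main}, these symbols and $\Lambda^{n-1}$ span $H^{n-1}(\Gamma(N);\C)$. Hence $Z=0$. \qed

\begin{thebibliography}{BLMM}
\small
\bibitem[Ash]{Ash} A. Ash, \emph{On the cohomology of $\SL_n(\Z)$}, arXiv:2402.08840.
\bibitem[AB]{AB} A. Ash, A. Borel, \emph{Generalized modular symbols}, in Lecture Notes in Math. 1447, Springer, 1990.
\bibitem[AG]{AG} A. Ash, D. Ginzburg, \emph{$p$-adic $L$-functions for $\GL(2n)$}, Invent. Math. 116 (1994).
\bibitem[AGR]{AGR} A. Ash, D. Ginzburg, S. Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. 296 (1993).
\bibitem[ANP]{ANP} G. Avramidi, T. T. Nguyen Phan, \emph{Flat cycles in the homology of $\Gamma\backslash\SL(m,\R)/\SO(m)$}, arXiv:1205.5016.
\bibitem[BS]{BS} U. Bader, R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint, 2023.
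\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020).
\bibitem[BLMM]{BLMM} N. Bergeron, Z. Li, J. Millson, C. Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).
\bibitem[BMM]{BMM} N. Bergeron, J. Millson, C. Moeglin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).
\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, in Lecture Notes in Math. 1041, Springer, 1984.
\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
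\bibitem[BG]{BG} L. Borisov, P. Gunnells, \emph{Toric modular forms and nonvanishing of $L$-functions}, J. Reine Angew. Math. 539 (2001).
\bibitem[Br1]{Br1} R. Branchereau, \emph{Eisenstein classes and generating series of modular symbols in $\SL_N$}, arXiv:2411.08690.
\bibitem[Br2]{Br2} R. Branchereau, \emph{Theta correspondence and the Borisov--Gunnells relations}, arXiv:2602.01473.
\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[Fr1]{Fr1} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem[Fr2]{Fr2} J. Franke, \emph{A topological model for some summand of the Eisenstein cohomology of congruence subgroups}, in Eisenstein series and applications, Birkh\"auser, 2008.
\bibitem[FJ]{FJ} S. Friedberg, H. Jacquet, \emph{Linear periods}, J. Reine Angew. Math. 443 (1993).
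\bibitem[FM]{FM} J. Funke, J. Millson, \emph{Boundary behaviour of special cohomology classes arising from the Weil representation}, J. Inst. Math. Jussieu 12 (2013).
\bibitem[GR]{GR} H. Grobner, A. Raghuram, \emph{On the arithmetic of Shalika models and the critical values of $L$-functions for $\GL_{2n}$}, Amer. J. Math. 136 (2014).
\bibitem[HR]{HR} G. Harder, A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Stud. 203, 2020.
\bibitem[JS1]{JS1} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).
\bibitem[JS2]{JS2} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).
\bibitem[JS3]{JS3} H. Jacquet, J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
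\bibitem[KM]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[LS]{LS} J.-S. Li, B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).
\bibitem[MW]{MW} C. Moeglin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Sp]{Sp} B. Speh, \emph{Unitary representations of $\GL(n,\R)$ with non-trivial $(\mathfrak g,K)$-cohomology}, Invent. Math. 71 (1983).
\bibitem[ST]{ST} D. Studenmund, B. Tshishiku, \emph{Counting flat cycles in the homology of locally symmetric spaces}, arXiv:2206.11986.
\bibitem[Su]{Su} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $\SL_n(\Z)$ est nulle}, C. R. Acad. Sci. Paris 281 (1975).
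\bibitem[Sun]{Sun} B. Sun, \emph{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. 168 (2019).
\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\end{thebibliography}
\end{document}
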